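\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sA}{\mathsf A}
\newcommand{\ban}{\mathsf{ban}}
\newcommand{\inn}{\mathsf{in}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\Ev}{\operatorname{Ev}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\rk}{\operatorname{rk}}

\title[Abelian fibered Calabi-Yau threefolds]{The Gromov-Witten potentials of Abelian fibered Calabi-Yau threefolds}
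\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to\PP^1$ be a Calabi-Yau threefold fibered by $(1,n)$-polarized Abelian surfaces, with a section and with irreducible normal crossing singular fibers. Each singular fiber is then a translation scroll or a banana fiber. Under mild conditions on the polarization, we prove modularity theorems for the Gromov-Witten potentials $F_{g,d}$ of $X$ in every genus $g$ and every degree $d>0$ over the base.

If there are no banana fibers, then $F_{g,d}$ is an eta quotient times a quasimodular form for $\Gamma_0(n)$, of total weight $4g-4$. This proves the quasimodularity conjectures of Hosono and Takagi. In general, the normalized degree $d$ partition function has meromorphic quasimodular coefficients after it is divided, once for each banana fiber, by the twelfth root of the corresponding series of Bryan's banana manifold.
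\end{abstract}

\maketitle

\section{Introduction}

\subsection{Curves in Abelian fibrations.}

Let $X$ be a Calabi-Yau threefold, by which we mean a smooth projective threefold with $K_X\cong\OO_X$ and $H^1(\OO_X)=0$. Suppose that $\pi:X\to\PP^1$ is a fibration by Abelian surfaces, and let $H$ be a $\pi$-ample line bundle. We sort the Gromov-Witten invariants $N_{g,\beta}$ by their degree $d$ over the base:
\[
F_{g,d}(q)=\sum_{\pi_*\beta=d}N_{g,\beta}\,q^{H\cdot\beta},\qquad
\sum_{d\ge0}Z_d(X)\,Q^d=\exp\Big(\sum_{d>0,\ g\ge0}F_{g,d}\,\lambda^{2g-2+2d}Q^d\Big).
\]
By Pardon's theorem \cite{Pa}, $\lambda^{-2d}Z_d(X)$ is also the expansion at $p=e^{i\lambda}$ of the degree $d$ part of the Donaldson-Thomas partition function, divided by the degree zero part.

Bryan \cite{Br} computed the degree zero part for the banana manifold
\[
X_\ban=\operatorname{Bl}_{\mathrm{diag}}(R\times_{\PP^1}R),
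\]
where $R$ is a generic rational elliptic surface. With Pietromonaco he showed that its potentials in genus $g\ge2$ are Siegel modular forms. The computation uses translations to move the whole count into the singular fibers, and this is impossible for curves which dominate the base.

For $d>0$, Oberdieck and Pixton \cite{OP2} proved quasimodularity for the Schoen threefold. Their proof depends on the fibers being products of elliptic curves. Oberdieck \cite{Ob} has conjectured quasimodularity for smooth families of Abelian varieties. The banana manifold in degree one is studied in \cite{Ban1}, where quasimodularity in the presence of singular fibers is raised as an open question. For a family of threefolds whose general fiber is a simple Abelian surface, Hosono and Takagi \cite{HT} made precise predictions by mirror symmetry. The basic question is the following.

\medskip
\noindent\fbox{\parbox{0.96\textwidth}{Are the potentials $F_{g,d}$ modular for all $g$ and all $d>0$, even when the general fiber of $\pi$ contains no elliptic curve?}}
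\medskip

We show that the answer is yes for a natural class of fibrations, up to a universal factor which is computed by $X_\ban$.

\subsection{Simple fibrations and their partition functions}

\begin{definition}\label{def:simple}
The triple $(X,\pi,H)$ is a \emph{simple fibration} of level $n$ if
\begin{enumerate}
\item $\pi$ has a section, which we take as zero, and the singular fibers are reduced and irreducible with normal crossings;
\item $H$ has type $(1,n)$ on the smooth fibers, is numerically invariant under $-1$, and has degree $0$ on the zero section;
\item every singular fiber contains a $1$-cycle of $H$-degree $1$.
\end{enumerate}
\end{definition}

Let $\Delta\subset\PP^1$ be the set of singular values. For $p\in\Delta$ the fiber $F_p$ is of one of two kinds (Proposition~\ref{prop:local}).
\begin{itemize}
\item A \emph{scroll} is a $\PP^1$-bundle over an elliptic curve, with two disjoint sections glued by a translation. Its \emph{type} $(a_p,b_p)$ records the degrees of a ruling and of the double curve. We have $a_pb_p=n$.
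\item A \emph{banana fiber} is a compactification of $(\mathbb C^*)^2$ by three rational curves through two points. Its \emph{type} $(h_1,h_2,h_3)$ records their degrees. We have $h_1h_2+h_2h_3+h_3h_1=n$.
\end{itemize}
In particular, condition (3) is automatic when $n$ is squarefree. There are no banana fibers exactly when $e(X)=0$.

Let $q=e^{2\pi i\tau}$ and $\bar\eta(q)=\prod_{m>0}(1-q^m)$. Let $\mu$ be the Mordell-Weil rank of $\pi$, and let $\Theta_X=\sum q^{H\cdot C}$, summed over the sections $C$. This is a theta series of weight $\mu/2$. Our main results are as follows.

\begin{theorem}\label{thm:main}
Let $X$ be a simple fibration of level $n$ with $e(X)=0$. For all $g\ge0$ and $d\ge1$, the series
\[
F_{g,d}(q)\prod_{p\in\Delta}\bar\eta(q^{a_p})^{d}
\]
is a holomorphic quasimodular form for $\Gamma_0(n)$, of weight $4(g+d-1)+d\mu/2$ and with the multiplier of $\Theta_X^d$.
\end{theorem}

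Here $\mu=|\Delta|-8$, so $F_{g,d}$ itself has weight $4g-4$. It follows that $F_{g,d}$ is determined by its first $O(g+d)$ coefficients.

For a power series $A$ in $\lambda$ we write $\overline A=A/A|_{\lambda=0}$. If $F_p$ is a banana fiber, let $H_p$ be the polarization of $X_\ban$ for which all twelve singular fibers have the type of $F_p$ (see \S\ref{sec:ref}).

\begin{theorem}\label{thm:banana}
Let $X$ be any simple fibration of level $n$. For all $d\ge1$ and $r\ge0$, the coefficient of $\lambda^r$ in
\[
\overline Z_d(X)\prod_{F_p\ \mathrm{banana}}\overline Z_d(X_\ban,H_p)^{-1/12}
\]
is a meromorphic quasimodular form of weight $2r$ for $\Gamma_0(n)$.
\end{theorem}

In degree zero, each banana fiber of a banana manifold contributes the twelfth root of the partition function of $X_\ban$ \cite{Br}. Theorem~\ref{thm:banana} is the form which this principle takes in positive degree.

Let $V_8$ be the Gross-Popescu threefold fibered by $(1,8)$-polarized Abelian surfaces \cite{GPo}. It carries a free action of $\ZZ_8\times\ZZ_8$. Put $\theta(q)=\sum_{m\in\ZZ}q^{m^2}$.

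\begin{corollary}[{\cite[Conjectures 1.3 and 7.7]{HT}}]\label{cor:HT}
For all $g\ge0$ and $d\ge1$,
\[
F_{g,d}(V_8)=\frac{P^A_{g,d}}{\bar\eta(q)^{8d}},\qquad
F_{g,d}(V_8/\ZZ_8^2)=\frac{P^B_{g,d}}{\bar\eta(q^8)^{8d}},\qquad
F_{g,d}(V_8/\ZZ_8)=\frac{P^C_{g,d}}{\bar\eta(q)^{8d}}.
\]
Here $P^A_{g,d}$ and $P^B_{g,d}$ are homogeneous polynomials of degree $2(g+d-1)$ in
\[
E_2(q),\quad\theta(q)^4,\quad\theta(q^2)^4,\quad\theta(q)^2\theta(q^2)^2,
\]
and $P^C_{g,d}$ is a polynomial of weight $4(g+d-1)$ in $E_2,E_4,E_6$.
\end{corollary}

\begin{remark}
We do not obtain a holomorphic anomaly equation or a closed formula for $Z_d$. We make no claim about the modularity of $Z_d(X_\ban)$ itself, or about the further identities among the three series which are conjectured in \cite{HT}.
\end{remark}

Lifting a map $\Sigma\to\PP^1$ to $X$ is a Noether-Lefschetz problem, and the source of modularity is the theta series of Kudla and Millson \cite{KM}. We use it in Mathai-Quillen form \cite{MQ}, as do Garc\'ia \cite{Ga} and Garc\'ia, Greer, and Iribar L\'opez \cite{GGI}. Poisson summation along isotropic sublattices is used to study its boundary behavior in \cite{FM}. The new steps here are the removal of the singular fibers in \S\ref{sec:remove} and the treatment of nodal curves in \S\ref{sec:theta}.

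\section{The reference threefolds}\label{sec:ref}

Let $\fa$ be the relative Lie algebra of $\pi$, and let $\Lambda$ be the direct image to $\PP^1$ of the local system of first homology groups of the smooth fibers. The following is proved in \S\ref{sec:geom}.

\begin{proposition}\label{prop:local}
Let $X$ be a simple fibration.
\begin{enumerate}
\item The smooth locus of $\pi$ is the group $X^\circ=\fa/\Lambda$. It acts on $X$, and $T^{\log}_{X/\PP^1}=\pi^*\fa$. Moreover $\fa\cong\OO(-1)^2$.
\item Each $F_p$ is a scroll or a banana fiber. Its monodromy $T$ is unipotent, and $\operatorname{coker}(T-1)$ is torsion free.
\item Over a small disc $D$ around $p$, with coordinate $\zeta$, there is a family of polarized degenerations $X_\sigma\to D$, $0\le\sigma\le1$. Here $X_0=X|_D$, and the \emph{standard model} $X_1$ depends only on the type of $F_p$. The stack $[X_\sigma/\fa]$ is independent of $\sigma$. Over $\RR$, the Hodge structure of $X_1$ is an orthogonal sum of two of rank two, each with period $\log\zeta/2\pi i$ or with constant period.
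\end{enumerate}
\end{proposition}

To each $p$ we attach a \emph{reference threefold} $X_p$. It has exactly twelve singular fibers, all of the type of $F_p$.

For a banana fiber we take $X_p=X_\ban$. The closures of the kernels of $(u,v)\mapsto u,\ v,\ u+v$ are divisors dual to the three banana curves. We let $H_p$ be their combination with coefficients $h_i$, corrected by a multiple of the fiber so as to have degree $0$ on the zero section.

For a scroll of type $(a,b)$ we take $X_p=R\times E$, with $E$ an elliptic curve. Its polarization is $a(\text{section}+\text{fiber})$ on $R$ plus $b$ points on $E$. This threefold is not Calabi-Yau: Proposition~\ref{prop:local} holds with $\fa=\OO(-1)\oplus\OO$. We therefore always count its curves relative to a smooth fiber $F_\infty=E_1\times E$, with $d$ simple contacts constrained to lie on $E_1\times\{0\}$. Accordingly, for a map $f:\Sigma\to\PP^1$, the symbols $f^*\fa$ and $f^{-1}\Lambda$ will in this case denote the subsheaves of sections whose $E$-component vanishes at these $d$ points.

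For $z\in H^2(R,\RR)$ orthogonal to the section and the fiber, let $Z_d(R\times E;z)$ be the series in which a class $\beta$ has the extra weight $e^{2\pi i z\cdot\beta}$.

\begin{theorem}[Oberdieck-Pixton]\label{thm:OP}
The coefficient of $\lambda^r$ in the series $\bar\eta(q^a)^{12d}Z_d(R\times E;z)$ converges on the upper half plane $\HH$. For $r=0$ it is $\Theta_{E_8}(a\tau,z)^d/d!$. For $z=0$ it is a quasimodular form of weight $4d+2r$ for $\Gamma_0(ab)$.
\end{theorem}

This is the computation of one half of the Schoen threefold in \cite[\S\S5--6]{OP2}, which combines the relative theory of $R$ with \cite{OP1} by the product formula. After multiplication by $\eta^{12d}$, the connected genus $g$ series is a sum of products of an $E_8$ quasi-Jacobi form of weight $2g-2+6d$ and a quasimodular form of weight $2g-2+2d$. The case $r=0$ is due to Bryan and Leung \cite{BL}.

Suppose that $A$ and $B$ are series defined for $X$ and for all the $X_p$. We write
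\[
A\sim B
\]
if on each of these threefolds $A/B$ is a product of factors, one for each singular fiber, which depend only on $d$, on the type, and on choices made in the standard model. Such factors cancel in
\[
\langle A\rangle=A(X)^{12}\Big/\prod_{p\in\Delta}A(X_p),
\]
so $A\sim B$ implies $\langle A\rangle=\langle B\rangle$. The class $z$ is represented by a form which vanishes over the discs $D$. It may be carried through \S\ref{sec:remove} without changing any local factor.

\section{Removing the singular fibers}\label{sec:remove}

\subsection{Overview}

In this section and in \S\S\ref{ss:lat}--\ref{ss:poisson}, $X$ is a simple fibration or a reference threefold. We fix $d\geq1$ and an integer $N$, and we work modulo $\lambda^N$.

We first pass to logarithmic invariants, for which lifting a map $f:\Sigma\to\PP^1$ to $X$ is a linear problem. The exponent of $\lambda$ is the number of branch points of $f$. If each $p$ is surrounded by $N$ annuli, then one of them contains no branch point. We deform the linear problem so that it splits along every such annulus. A dimension count shows that only a scalar is transmitted across the annulus. As a result, up to local factors, we may discard all maps with a branch point near $\Delta$.

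\subsection{Reduction to logarithmic invariants}

Let $Z_d^{\log}$ count stable log maps \cite{GS} to $(X,\bigcup F_p)$ with $d$ unordered simple contacts along each $F_p$. The domain may be disconnected, but no connected component may lie in a fiber.

\begin{proposition}\label{prop:log}
$Z_d\sim Z_d^{\log}$.
\end{proposition}

\begin{proof}
In $X\times\mathbb A^1$, blow up the strata of the $F_p\times\{0\}$ in order of increasing dimension. After a base change and a subdivision if necessary, this is a simple normal crossings degeneration. One component $X'$ of the special fiber is a log modification of $(X,\bigcup F_p)$, and all other strata lie over $\Delta$. For $R\times E$, the fiber $F_\infty$ is carried along as a horizontal boundary.

The degeneration formula \cite[Thm~B, Cor.~8.4.2]{MR} is a sum over rigid tropical curves. Each term is an integral over the product of the virtual classes of the vertices. The integrand is the strict transform of the diagonal, pulled back from a product of log modifications of the evaluation spaces.

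Consider the vertex $X'$. Its legs over $p$ have positive contact orders with $F_p$, and these add up to $d$. If there are $c_p$ such legs, its virtual dimension is $\sum_p(c_p-d)$, after imposing the conditions at $F_\infty$ if there are any. So only simple contacts contribute. The class of this vertex is then a zero-cycle, whose degree is a coefficient of $Z_d^{\log}$ by \cite{AW}. Its evaluation space is connected, so it may be replaced by a multiple of a general point.

What remains is a product over $p$ of numbers computed on the strata over $p$. These are constant along the deformation $X_\sigma$, so they depend only on the type. Dividing by the same identity for $d=0$ removes the connected components which lie in fibers.
\end{proof}

\subsection{The linear problem}

Let $S$ be the corresponding space of stable log maps $f:\Sigma\to(\PP^1,\Delta)$, with $r=2g-2+2d<N$ branch points. We have $H^0(\Sigma,f^*\fa)=0$. By Riemann-Roch, the spaces $H^1(\Sigma,f^*\fa)$ form a bundle $V$ on $S$ of real rank $2r$.

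Let $\cT$ be the analytic stack of stable log maps $x:\Sigma\to[X/\fa]$ with the same contact conditions. A point $x$ consists of a map $f$, an $f^*\fa$-torsor $P_x$ on $\Sigma$, and an equivariant log map $P_x\to X$. The lifts to $[X/\fa]$ of a map to $[X/X^\circ]$ are permuted simply transitively by $H^1(\Sigma,f^{-1}\Lambda)$, and each extends uniquely to nearby maps. Hence $\cT$ is \'etale over the algebraic stack \cite{Wi} of log maps to $[X/X^\circ]$.

Since $[X/\fa]$ is log \'etale over $\PP^1$, the stack $\cT$ has a virtual class of dimension $r$. Its obstruction theory, relative to the stack of log structures, is
\begin{equation}\label{eq:pot}
R\Gamma\big(\Sigma,[T^{\log}_\Sigma\to f^*T^{\log}_{\PP^1}]\big).
\end{equation}
Stabilization gives a map $\cT\to S$, and $s(x)=[P_x]$ is a section of $V$ over $\cT$. Its zero locus is the space of stable log maps to $X$. By Proposition~\ref{prop:local}(1) and the functoriality of virtual classes, the virtual class of this locus is the localized Euler class of $s$ applied to $[\cT]^{\mathrm{vir}}$.

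A smooth section $u$ of $P_x$ gives a map $\Sigma\to X$, whose $H$-degree we call $\deg x$. Away from $\Delta$, the polarization is a flat symplectic form $\omega$ on $\Lambda_\RR=\fa$. Regarded as a semipositive $2$-form on $X$, it is the curvature of the canonical metric on $H$. Over tiny discs around $\Delta$, interpolate between this metric and a smooth fiberwise positive one, using a cutoff function on the base. The resulting curvature $\omega'$ equals $\omega$ outside the tiny discs. It becomes K\"ahler after adding a form from the base. We make the same choice on each $X_\sigma$.

\subsection{Cutting along circles}\label{ss:cut}

Around each $p$ choose disjoint closed concentric annuli $A_1,\dots,A_N$, outermost first, with central circles $\Gamma_i$. They lie in the part $|\zeta|<e^{-d}$ of $D$ and outside the tiny discs. We use the same radii for all fibers of a given type. Call $A_i$ \emph{free} if it contains no branch point of $f$.

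We order the branch points, by pulling everything back along the finite flat map $(\PP^1)^r\to\operatorname{Sym}^r\PP^1$ and dividing by $r!$. Let $\xi_i\in[0,1]$ be the product, over the branch points, of a smooth function which is $0$ near $\Gamma_i$ and $1$ outside $A_i$. Where $\xi_i>0$, the map $f$ is \'etale over $\Gamma_i$. Choose smooth monotone functions of $\xi_i$ as follows:
\begin{itemize}
\item $t_i$ goes from $1$ to $0$ as $\xi_i$ crosses $[0.1,0.2]$;
\item $\psi_i$ goes from $0$ to $\pi/2$ as $\xi_i$ crosses $[0.3,0.4]$;
\item $\vartheta_i$ goes from $0$ to $\pi/2$ as $\xi_i$ crosses $[0.5,0.6]$.
\end{itemize}
Between $\Gamma_i$ and $\Gamma_{i+1}$, or inside $\Gamma_N$ if $i=N$, replace $X$ by $X_\sigma$ with $\sigma=1-\prod_{k\le i}\cos^2\psi_k$. Thus $\sigma$ jumps across $\Gamma_i$ only in the interior of $\{t_i=0\}$. Everything inside a free annulus is the standard model.

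Let $\gamma$ be a component of $f^{-1}(\Gamma_i)$, with angular coordinate $\theta=\arg\zeta$. Let $\nabla$ be the flat connection and $J$ the complex structure of the fibers. The operator $\sA=-J\nabla_\theta$ is self-adjoint for $\langle v,v'\rangle=\int_\gamma\omega(v,Jv')\,d\theta$. Its kernel is $H^0(\gamma,\Lambda_\RR)$. A section $u$ of $P_x$ along $\gamma$ decomposes uniquely as
\[
u=u_0+v_++v_-,
\]
where $v_\pm$ lie in the positive and negative spectral subspaces and $m=\sA u_0$ is flat. The vector $m$ depends only on $x$, and it lies in a lattice.

We cut $\Sigma$ along $\gamma$ and replace the continuity of $u$ by the condition
\begin{equation}\label{eq:cut}
u^{\out}-u^{\inn}=\ell m+(1-t)\big(v_+^{\out}-v_-^{\inn}\big),\qquad t=t_i,\quad \ell=\frac{1-t}{t}.
\end{equation}
For $t=1$ nothing has changed. For $t=0$ we discard all $x$ with $m\ne0$, and we keep the name $\cT$ for the remaining open set. Condition \eqref{eq:cut} then says that
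\[
v_+^{\inn}=0,\qquad v_-^{\out}=0,\qquad u_0^{\inn}=u_0^{\out}.
\]
These are Atiyah-Patodi-Singer conditions \cite{APS}, together with the matching of two flat sections. They make sense with a different $J$ on each side.

Filling in the jump by linear interpolation (through $u_0$, if $t=0$) gives the \emph{area identity}
\begin{equation}\label{eq:area}
\deg x=\int u^*\omega'+\sum_\gamma\Big(\ell|m|^2+\frac{1-t^2}{2}\big(\langle\sA v_+^{\out},v_+^{\out}\rangle-\langle\sA v_-^{\inn},v_-^{\inn}\rangle\big)\Big).
\end{equation}
Every term of the sum is nonnegative.

From now on $V$ denotes the cokernel of $\bar\partial$ on $f^*\fa$ with the conditions \eqref{eq:cut}. The section $s(x)\in V$ is the obstruction to finding a holomorphic section of $P_x$ which satisfies them.

\begin{lemma}\label{lem:proper}
$V$ is a smooth oriented bundle of rank $2r$, and $s$ is smooth. The space $\cT$ is Hausdorff. If $C\subset V$ is compact, then $\{x: s(x)\in C,\ \deg x\le k\}$ is compact for every $k$, and empty for $k\ll0$. All of this holds uniformly along the homotopy to the original problem which first scales $\sigma$ to $0$ and then scales $1-t_i$ to $0$.
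\end{lemma}

\begin{proof}
For a section which is holomorphic near the cut, $v_+^{\out}$ and $v_-^{\inn}$ depend compactly on the section. So \eqref{eq:cut} is a compact perturbation of continuity. Changing $\sigma$ preserves the Fredholm property, because $\sigma$ jumps only where the two sides have separate elliptic boundary conditions. This gives the index and the orientation. The nodes of $\Sigma$ stay away from the cuts. Computing with a holomorphic \v Cech complex away from the cuts therefore shows that the family is smooth.

Apply \eqref{eq:area}, with $\omega$ in place of $\omega'$, to an element $v$ of the kernel. The left side is $0$. There is no contribution from $\Delta$, since $\int\omega(v,\nabla v)$ over $|\zeta|=\varepsilon$ tends to $0$. Hence $v$ is flat and has no jumps, so $v\in H^0(\Sigma,f^*\fa)=0$.

Locally on $S$, choose a space of $f^*\fa$-valued $(0,1)$-forms which maps isomorphically to $V$. By unique continuation we may take them supported away from the nodes, markings, and cuts. Then $P_x$ has a unique section $u$ satisfying \eqref{eq:cut} such that $\bar\partial u$ is the form representing $s(x)$. This $u$ is a stable solution of an inhomogeneous Cauchy-Riemann equation in $X$.

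Take a sequence for which $s(x)$ is bounded and $\deg x$ is bounded above. By \eqref{eq:area}, the energies and the cut terms are bounded, and $\deg x$ is bounded below. Away from the cuts, a subsequence converges by Gromov compactness. Near the cuts the fibers are tori, so the sections and their jumps converge weakly, and the homotopy class across each cut stabilizes. Since $\ell|m|^2$ is bounded and $m$ lies in a lattice, $m=0$ if $t\to0$.

The induced maps to the Artin fan of $X$ are holomorphic, because $\fa$ acts trivially on it. Log enhancements depend only on these maps, and forgetting the enhancement is finite \cite{GS,ACMW}. So a further subsequence converges in $\cT$. Stable limits and their log enhancements are unique, so $\cT$ is Hausdorff.
\end{proof}

Consequently, for any Thom form $\Phi$ of $V$ with compact support,
\begin{equation}\label{eq:Zlog}
Z_d^{\log}=\oint1,\qquad\text{where}\quad\oint\alpha=\sum_r\lambda^r\int_{[\cT]^{\mathrm{vir}}}q^{\deg}\,\alpha\wedge s^*\Phi.
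\end{equation}
To integrate a function $\alpha$ which is not constant, we need a specific $\Phi$ and a specific current representing the virtual class. We choose these next.

\subsection{Factorizable forms}\label{ss:fact}

A \emph{region} $\rho$ is the closure of a component of the complement in $\PP^1$ of some of the circles $\Gamma_i$. Its weight is
\[
\varphi_\rho(\vartheta)=\prod_{\Gamma_i\subset\partial\rho}\sin\vartheta_i\prod_{\Gamma_i\subset\operatorname{int}\rho}\cos\vartheta_i.
\]
If each $\Gamma_i$ is selected independently with probability $\sin^2\vartheta_i$, then $\varphi_\rho^2$ is the probability that $\rho$ occurs in the resulting decomposition.

Let $S_\rho$ be the space of restrictions $\Sigma_\rho\to\rho$ of our maps. Let $\cT_\rho$ be the space of their lifts to $[X/\fa]$, together with a flat trivialization of $P_x$ along $\partial\Sigma_\rho$. For a boundary circle $\gamma$, this trivialization gives a point of the compact group $\Ev_\gamma$ of flat sections of $X$ along $\gamma$. If $\gamma$ has degree one, then $\Ev_\gamma$ is connected by Proposition~\ref{prop:local}(2).

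On $\partial\Sigma_\rho$, impose the Atiyah-Patodi-Singer condition and require $u_0$ to be the given trivialization. Together with \eqref{eq:cut} in the interior, this defines a bundle $V_\rho$ on $S_\rho$ and a section $s_\rho$ over $\cT_\rho$. Consider a decomposition into regions of nonzero weight. Then $\cT$ is the quotient of the fiber product of the $\cT_\rho$ over the $\Ev_\gamma$ by the vector space $\bigoplus_\gamma H^0(\gamma,\Lambda_\RR)$. Likewise $V$ is the quotient of $\bigoplus V_\rho$ by this space, and $s$ is induced by $\bigoplus s_\rho$. The degree is additive, if on each region we subtract the area of the zero section.

Choose on each $V_\rho$ a compactly supported Thom form which is symmetric under $-1$. On each $H^0(\gamma,\Lambda_\RR)$ choose such a form with the additional property that its lattice translates add up to a constant form. Let $\Phi$ be the direct image of their product under
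\begin{equation}\label{eq:mix}
\bigoplus_\rho V_\rho\ \oplus\ \bigoplus_\gamma H^0(\gamma,\Lambda_\RR)\longrightarrow V.
\end{equation}
Here $V_\rho$ has coefficient $\varphi_\rho(\vartheta)$. A flat section over $\Gamma_i$ maps to $\sin\vartheta_i$ times the class of the corresponding jump. The map is surjective. A summand whose coefficient vanishes simply integrates to $1$, so it need not be defined there. Hence $\Phi$ is a Thom form on all of $S$.

We treat the virtual class in the same way. Let $\Ob$ be the obstruction sheaf of \eqref{eq:pot}. For a smooth surjection $\mathcal E\to\Ob$ from a vector bundle, the intrinsic normal cone pulls back to a cycle in $\mathcal E$ which is locally diffeomorphic to an analytic cycle. Integrating a Thom form of $\mathcal E$ over it gives a closed current of order zero on $\cT$. This current represents $[\cT]^{\mathrm{vir}}$: two choices are compared through their direct sum, and one of them can be taken holomorphic (cf.\ \cite{LT}).

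The complex in \eqref{eq:pot} is exact wherever $f$ is \'etale. So along a decomposition, $f$ deforms independently in the different regions, $\Ob=\bigoplus\Ob_\rho$, and the cone is a product. We choose $\mathcal E_\rho\to\Ob_\rho$ and a Thom form on each $S_\rho$, and use $\bigoplus\mathcal E_\rho\to\Ob$ with the coefficients $\varphi_\rho(\vartheta)$.

For regions contained in a disc $D$, we make all choices once and for all in the standard model. We call data constructed in this way \emph{factorizable}.

\begin{lemma}\label{lem:fact}
Restrict to the locus where $A_j$ is free. Let $\alpha$ and $\beta$ be bounded Borel functions of the branch points outside and inside $\Gamma_j$ respectively. Then
\[
\oint\alpha\beta=O(\alpha)\,I(\beta),
\]
where $O(\alpha)$ is independent of $\beta$. The factor $I(\beta)$ is an integral in the standard model, over covers of the disc which are trivial along $\Gamma_j$.
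\end{lemma}

\begin{proof}
Regions which cross $\Gamma_j$ have weight zero. The weight of any other region depends only on its own side. So the integrand is the integral over $\Ev=\prod_\gamma\Ev_\gamma$ of the product of an outer and an inner integrand. The summands of \eqref{eq:mix} belonging to $\Gamma_j$ average the inner one over the identity component of $\Ev$.

Suppose that $f^{-1}(\Gamma_j)$ has $c$ components, and that $r_\inn$ branch points lie inside. We claim that
\begin{equation}\label{eq:rank}
\rk V_\inn=2r_\inn-2(d-c).
\end{equation}
Trivialize $\fa=\OO^2$ on $D$ using Proposition~\ref{prop:local}(3), and let $|\zeta|=e^{-L}$ on $\Gamma_j$. On a summand with period $\log\zeta/2\pi i$, the form $\langle\sA v,v\rangle$ is a positive multiple of
\[
\int_\gamma\Big(\operatorname{Im}(\bar v\,\partial_\theta v)+\frac{(\operatorname{Im}v)^2}{L}\Big)d\theta.
\]
On a constant summand the second term is absent. The form is nonnegative on the Fourier modes of frequency $\ge0$. It is negative definite on the remaining modes, since their frequencies are at most $-1/d$ and $L>d$.

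The span of the negative modes therefore projects isomorphically onto the negative spectral subspace. So our boundary condition is homotopic to the condition that $v$ extend holomorphically over a disc glued to each $\gamma$ and vanish at its center. This is a complex linear problem on a closed curve, of arithmetic genus $g'$ say. Its cokernel has real rank $4(g'+c-1)$, and Riemann-Hurwitz gives \eqref{eq:rank}. The same homotopy on the outer side shows that the orientation of $V$ is a product orientation.

The inner virtual current has real dimension $2r_\inn$ over $\Ev$. Pushing the inner integrand forward to $\Ev$ thus gives a form of degree $-2(d-c)$. It vanishes unless $c=d$. If $c=d$ it is a translation invariant function on a connected group, hence a constant.
\end{proof}

\subsection{Discarding the branch points near $\Delta$}

Let $h_p$ be the product, over the branch points, of a smooth function which is $0$ near $p$ and $1$ outside the tiny disc. Put
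\[
h=\prod_p h_p,\qquad Y=\oint h.
\]

\begin{proposition}\label{prop:transfer}
\begin{enumerate}
\item $Z_d^{\log}\sim Y$.
\item Let $(s_\kappa,\Phi_\kappa)$, $0\le\kappa\le1$, be a homotopy of factorizable data over a neighborhood of the support of $h$, symmetric under $-1$. Suppose that the sums over $x$ converge smoothly, either as formal series in $q$ or for a fixed $\tau$. Then $Y_0\sim Y_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We insert one $h_p$ at a time. Let $I_j$ and $I'_j$ be the inner factors at $\Gamma_j$ for the functions $1$ and $h_p$. Both are $1+O(\lambda)$, since $d$ unramified discs have exactly one lift through each point of $\Ev$. Decompose according to the outermost free annulus and apply Lemma~\ref{lem:fact}. This gives
\begin{equation}\label{eq:rec}
\oint=\sum_jO_jI_j+O(\lambda^N),\qquad I_j=\sum_{k>j}U_{jk}I_k+O(\lambda^{N-j}).
\end{equation}
Each annulus which is not free uses up a branch point. Hence $O_j=O(\lambda^{j-1})$ and $U_{jk}=O(\lambda^{k-j-1})$. After inserting $h_p$, the same equations hold for the $I'_j$, with the same $O_j$ and $U_{jk}$.

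Put $c_j=I'_j/I_j$. Then
\[
(c_j-c_{j+1})I_j=\sum_{k>j+1}U_{jk}I_k\,(c_k-c_{j+1})+O(\lambda^{N-j}).
\]
By descending induction, $c_j-c_{j+1}=O(\lambda^{N-j})$. Therefore $O_j(c_j-c_1)=O(\lambda^N)$ for all $j$. So inserting $h_p$ multiplies the integral by the local factor $c_1$.

(2) The pulled back Thom form is closed on the product with $[0,1]$. Its $\kappa$-derivative is therefore $d\Psi$, where $\Psi$ is its $d\kappa$-component. By Stokes' theorem, $\partial_\kappa Y$ is a sum over $p$ of integrals of $-dh_p\wedge\Psi$, weighted by the other $h_{p'}$.

Along a free annulus around $p$, the $d\kappa$ comes from either the outer or the inner factor. In the first case the inner factor contains $dh_p$, so it pushes forward to an invariant form of degree $1-2(d-c)$ on $\Ev$. This form is fixed by $-1$, and $-1$ negates invariant $1$-forms. So it is zero.

In the second case the inner factor pushes forward to a constant $I''_j$, as in Lemma~\ref{lem:fact}. The same vanishing shows that the $I''_j$ satisfy \eqref{eq:rec}. The argument of (1) now gives
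\[
\partial_\kappa Y=\Big(\sum_p I''_1/I_1\Big)Y.
\]
Each summand is local and is $O(\lambda)$. Integrating in $\kappa$ proves (2).
\end{proof}

\section{The theta series calculation}\label{sec:theta}

On the support of $h$, the map $f$ is \'etale near $\Delta$, and $Y$ is an integral over $S$ of a sum over a lattice. This lattice degenerates when $\Sigma$ acquires nodes. We will use Gaussian Thom forms whose variance in the degenerating directions is a large number $R$. (The rational elliptic surface will not reappear by name.) Up to an error $O(e^{-cR})$, the lattice sum is then a Siegel theta series at every point of $S$. We never need the integrals to converge as $R\to\infty$.

\subsection{The lattices}\label{ss:lat}

The fiber of $\cT\to S$ is now a subgroup $K_f$ of $K=H^1(\Sigma,f^{-1}\Lambda)$, and $s$ is linear on it. Cup product and $\omega$ give a symmetric form on $K$, and $\deg x=x^2/2$.

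By a \emph{neck} $e$ we mean a cut circle, a node of $\Sigma$, or the vanishing cycle of a nearby node. Let $W_e\subset K_\RR$ be the image of $H^0(e,\Lambda_\RR)$ under the coboundary map. For a scroll reference threefold we also count the contact points with $F_\infty$ as necks, with $H_1(E,\RR)$ in place of $H^0(e,\Lambda_\RR)$.

The $W_e$ are isotropic and mutually orthogonal. A class restricts to zero on a circle $e$ exactly when it is orthogonal to $W_e$. Thus $K$ is the orthogonal complement of the $W_e$ of the nodes in the lattice of a topological smoothing. Likewise $K_f$ is cut out of $K$ by the $W_e$ of the cuts with $t=0$. The radical of $K_f$ is spanned by these two kinds of $W_e$ and those of the contact points.

\begin{lemma}\label{lem:lattice}
Let $W\supset\rad K_{f,\RR}$ be a sum of spaces $W_e$, of dimension $w$. Let $\overline K$ be the quotient of $K\cap W^\perp$ by its radical.
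\begin{enumerate}
\item $\overline K$ has signature $(d\mu+2r-w,\ 2r-w)$.
\item $\overline K$ is even, of level dividing $n$. Its discriminant, up to sign and squares, depends only on $X$ and $d$.
\item The map $s:W^\perp\to V$ is surjective, and its kernel is a maximal positive definite subspace.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Zucker's theorem \cite{Zu}, the cohomology of $f^{-1}\Lambda$ on the normalization of $\Sigma$ is a polarized Hodge structure of weight two. Its $(0,2)$ part is $H^1$ of $f^*\fa$. The conditions at nodes and contact points enlarge $K_\RR$ and $V$ by the same real vector space. So the negative index of $K$ plus the dimension of its radical is $\rk V=2r$. This sum does not change when we pass to $W^\perp$.

An Euler characteristic count shows that $\rk\overline K+2w-4r$ depends only on $X$ and $d$. For $r=0$, the lattice is the sum of $d$ copies of the Mordell-Weil lattice, so this number is $d\mu$.

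(2) These properties pass to isotropic subquotients, so we may assume that $\Sigma$ is a topological smoothing. Since $\operatorname{coker}(T-1)$ is torsion free, the dual lattice is $H^1(\Sigma,f^{-1}\Lambda^\vee)$ modulo torsion. For $x$ in the lattice, $x^2/2$ is the degree of $H$ on a smooth section which vanishes near $f^{-1}(\Delta)$. For $x$ in the dual lattice, $nx^2/2$ is in the same way the degree of the dual polarization, namely the inverse determinant of the Fourier-Mukai transform of $H$. Both are integers, which gives evenness and the level.

Let $\mathcal Q=\Lambda^\vee/\Lambda$. By Poincar\'e duality, the discriminant is the multiplicative Euler characteristic of $f^{-1}\mathcal Q$ up to squares. The general stalk of $\mathcal Q$ has order $n^2$. So the discriminant is $\prod_p|\mathcal Q_p|^d$ up to squares.

(3) The area identity also holds for real classes. It shows that $\ker s$ is positive definite. By (1), a positive definite subspace has codimension at least $2r=\rk V$.
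\end{proof}

\subsection{Lengthening the necks}\label{ss:necks}

Given a metric on $H^0(e,\Lambda_\RR)$, let $w_{e,i}\in W_e$ be the images of an orthonormal basis. Put
\[
m_e(x)=\big((x,w_{e,i})\big)_i,\qquad L_ex=\sum_i(x,w_{e,i})\,w_{e,i}.
\]
For a cut circle, $m_e$ is the vector $m$ of \S\ref{ss:cut}. Let $s_0$ be the section obtained by omitting the term $\ell m$ from \eqref{eq:cut}. Then
\begin{equation}\label{eq:s}
s(x)=s_0(x_0),\qquad x_0=x-\sum_e\ell_eL_ex,\qquad x^2=x_0^2+2\sum_e\ell_e|m_e|^2,
\end{equation}
where the sums are over the cut circles. Lemma~\ref{lem:lattice}(3) holds for $s_0$, with the same proof.

We now extend the sums in \eqref{eq:s} to all necks. Near each nodal locus of each $S_\rho$, choose a metric on $H^0(e,\Lambda_\RR)$ and a smooth function $t_e\in[0,1]$. We take $t_e=0$ near the locus, and $t_e=1$ outside a neighborhood so small that the vanishing cycles with $t_e<1$ are disjoint from each other and from the cuts. Average these choices with the weights $\varphi_\rho(\psi)^2$, and put $\ell_e=(1-t_e)/t_e$. The result depends only on one side of any circle with $\vartheta_i>0$, so it is factorizable. As before, we discard $x$ if $t_e=0$ and $m_e(x)\ne0$. For contact points we put $t_e=0$.

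The new section is joined to the old one by scaling $1-t_e$. This homotopy is proper in bounded degree. Indeed, if $s(x)$ is bounded then $x_0^2$ is bounded below. By \eqref{eq:s}, $\ell_e|m_e|^2$ is then bounded, and hence so is $\ell_eL_ex$. So the old section is bounded on $x$, and Lemma~\ref{lem:proper} applies. By Proposition~\ref{prop:transfer}(2), $Y$ changes only by local factors.

After this change there is a simple local description. Near any point of $S$ there is a fixed lattice $K_0$, namely the classes with $m_e=0$ for every $e$ whose $t_e$ vanishes identically there. The section $s_0$ is smooth on $K_0$, and it is surjective with maximal positive kernel. The lattice $K_f\subset K_0$ is cut out by the necks with $t_e(f)=0$.

If $\eta\in V^\vee$ kills $s_0(\rad K_f)$, then $\eta\circ s_0=-(\iota\eta,\cdot\,)$ for some $\iota\eta\in K_{f,\RR}$, unique modulo the radical. Call a smooth metric $g$ on $V^\vee$ \emph{adapted} if $g(\eta)=-(\iota\eta)^2$ for all such $\eta$, at every point. Locally, this formula for $K_0$ defines a smooth metric on a subbundle, and any extension of it is adapted. The condition is convex, so adapted metrics exist.

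The same discussion applies to $V_\rho$, with the lattice $K_\rho=H^1(\Sigma_\rho,\partial\Sigma_\rho;f^{-1}\Lambda)$. The boundary circles are then necks with $t_e=0$. Along a decomposition, $K_{f,\RR}/\rad$ is the orthogonal sum of the corresponding regional spaces, compatibly with $s_0$. Hence if the $g_\rho$ are adapted, so is $g=\sum\varphi_\rho(\vartheta)^2g_\rho$.

For $R\ge1$, let $\kappa_e$ be a smooth function of $t_e$ with the following properties. It equals $\ell_e$ when $\ell_e\le R$. Otherwise it lies between $R$ and $\min(\ell_e,2R)$, and it is constant for $\ell_e\ge3R$. Its derivatives are bounded by powers of $R$. Put
\begin{equation}\label{eq:gR}
g_R(\eta)=g(\eta)+2\sum_e\kappa_e\sum_i\eta(s_0w_{e,i})^2,
\end{equation}
and let $|\cdot|_R$ be the dual norm on $V$.

Define $g_{\rho,R}$ in the same way, counting boundary necks with a factor $\frac12$. Then $g_R=\sum\varphi_\rho^2g_{\rho,R}$. (Where $\sigma$ jumps, use the average of the two metrics on the neck.) Let $y=\operatorname{Im}\tau$. In \eqref{eq:mix}, replace the Thom form of each $V_\rho$ by the Mathai-Quillen form \cite{MQ} with Gaussian $e^{-2\pi y|v|^2}$ for $g_{\rho,R}$. For its connection, take a fixed connection and add the usual correction which makes it metric.

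This defines a factorizable Thom form $\Phi_R$ and a series $Y_R$. Before averaging over the summands $H^0(\gamma,\Lambda_\RR)$, the form $\Phi_R$ is locally
\begin{equation}\label{eq:MQ}
P(\sqrt y\,v,\sqrt y\,dv)\,e^{-2\pi y|v|_R^2}.
\end{equation}
Here $P$ is an even polynomial of degree at most $2r$. Its coefficients are differential forms on $S$ of size $O(R^C)$. Mathai-Quillen forms have this shape, and Gaussian integration along the kernel of \eqref{eq:mix} preserves it.

\begin{lemma}\label{lem:major}
Put $M(x)=x^2+2|s(x)|_R^2$. Uniformly on the support of $h$, every $x\in K_f$ satisfies
\[
M(x)\ge\tfrac12\sum_e\ell_e|m_e|^2,\qquad |x|\le CR\,(1+M(x)).
\]
\end{lemma}

\begin{proof}
Since $g$ is adapted, the form $M_0(x)=x^2+2|s_0x|_g^2$ is positive definite on $K_{f,\RR}$. This is uniform, because the condition defining adaptedness for a given set of necks persists on the compact closure of the locus where it is imposed.

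Dualizing \eqref{eq:gR} and using \eqref{eq:s}, we find that $M(x)$ is the minimum over vectors $a_e$ of
\[
M_0\Big(x_0-\sum_{e,i}a_{e,i}w_{e,i}\Big)+\sum_e\Big(2\ell_e|m_e|^2+2a_e\cdot m_e+\frac{|a_e|^2}{\kappa_e}\Big).
\]
As $\kappa_e\le\ell_e$, the term for $e$ is at least $\frac12\ell_e|m_e|^2+|a_e|^2/(3\kappa_e)$. This proves the first bound. The second follows, because $\kappa_e\le2R$ and $|m_e|\le C|m_e|^2$ for lattice vectors.
\end{proof}

The term of $x$ in $\sum_xq^{x^2/2}s(x)^*\Phi_R$ is bounded by $e^{-\pi yM(x)}$ times a polynomial in $R$ and $M(x)$. The same is true of its derivatives. So the sum converges smoothly, also where some $t_e\to0$. These bounds survive a bounded translation in $V$. They therefore hold along the homotopy which convolves the compactly supported form scaled by $\cos\kappa$ with the Gaussian form scaled by $\sin\kappa$. Proposition~\ref{prop:transfer}(2) gives $Y\sim Y_R$.

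By one more homotopy we may shrink the support of $\Phi$, apart from the translations in the radical, into $|v|_g<1$. Then $M_0\ge0$ and \eqref{eq:s} show that only classes with $x^2>-2$ contribute to $Y$, and hence only classes with $x^2\ge0$. By Lemma~\ref{lem:major}, each coefficient of $\lambda$ in $Y$ is a power series in $q$ with polynomially bounded coefficients. In summary,
\begin{equation}\label{eq:summary}
\langle Z_d\rangle\equiv\langle Y\rangle\equiv\langle Y_R\rangle\pmod{\lambda^N},\qquad Y|_{\lambda=0}=Y_R|_{\lambda=0}=\frac{\Theta_X^d}{d!}.
\end{equation}
For a scroll reference threefold, $\Theta_X$ means $\Theta_{E_8}(a\tau,z)$.

\subsection{Poisson summation}\label{ss:poisson}

Call a family of functions $G_R$ on $\HH$ \emph{almost modular} of weight $k$ if
\[
G_R=\sum_{i=0}^{i_0}y^{-i}f_{i,R}+O(e^{-cR}),\qquad f_{i,R}=O(R^C),
\]
locally uniformly in $\tau$. Here $i_0$ is independent of $R$. Each $f_{i,R}$ transforms under $\Gamma_0(n)$ with weight $k-2i$ and a fixed multiplier, but it need not be holomorphic. Products of almost modular families are almost modular. Quasimodular forms are almost modular, since $E_2-3/(\pi y)$ has weight $2$.

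\begin{proposition}\label{prop:poisson}
Let $z=0$. The coefficient of $\lambda^r$ in $Y_R$ is almost modular of weight $d\mu/2+2r$, with the multiplier of $\Theta_X^d$.
\end{proposition}

\begin{proof}
The virtual current has finite mass and does not depend on $R$. So it suffices to prove the statement for $\sum_xq^{x^2/2}s(x)^*\Phi_R$ at each point $f$, with uniform bounds. Let $W$ be the sum of the $W_e$ with $\ell_e>R$, including those with $\ell_e=\infty$, and let $w=\dim W$.

If $x$ is not orthogonal to $W$, then $M(x)\ge cR$. By Lemma~\ref{lem:major}, all such terms together contribute $O(e^{-cR})$.

On $W^\perp$, the factor $q^{x^2/2}$ is invariant under $W$. By \eqref{eq:gR}, we have $|s(x)|_R^2\le C|x|^2/R$ for $x\in W$. Apply Poisson summation along $K\cap W$. The nonzero Fourier modes contribute $O(e^{-cR})$, so the sum along $W$ may be replaced by an integral.

This integral absorbs the translations by $\sin\vartheta_i\cdot a$ in \eqref{eq:mix}, since they lie in $W$. The only trace they leave is in terms containing $d(\sin\vartheta_i)$. These are linear in $a$, and so they average to zero. By \eqref{eq:MQ}, what remains is
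\begin{equation}\label{eq:theta}
y^{-w/2}\sum_{x\in\overline K}\overline P(\sqrt y\,x)\,e^{-2\pi y|\bar s(x)|^2}q^{x^2/2}.
\end{equation}
Here $\overline P$ is even of degree at most $2r$, and $|\bar s(x)|$ is the quotient norm in $V/s(W)$.

The dual of this norm is the restriction of $g_R$ to the annihilator of $s(W)$. There only necks with $\kappa_e=\ell_e$ contribute. By \eqref{eq:s}, the functional $-\eta\circ s$ is represented by $\iota\eta-\sum\ell_eL_e\iota\eta$, whose square is exactly $-g_R(\eta)$. Hence $|\bar s(x)|^2=-x_-^2$, where $x=x_++x_-$ is the orthogonal decomposition with $x_+\in\ker\bar s$. So \eqref{eq:theta} is a Siegel theta series.

Expand $\overline P$ in Hermite polynomials of bidegree $(\alpha,\beta)$ in $(x_+,x_-)$. By \cite[Thm~4.1]{Bo1} and Lemma~\ref{lem:lattice}(1), the corresponding part of \eqref{eq:theta} is $y^{-i}$ times a function of weight $d\mu/2+\alpha-\beta$, where $2i=2r-\alpha+\beta$. The number $i$ is an integer between $0$ and $2r$, and the weight is $d\mu/2+2r-2i$. Lemma~\ref{lem:major} gives the bound $O(R^C)$.

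For an even lattice of level dividing $n$, the multiplier on $\Gamma_0(n)$ depends only on the signature and on the discriminant modulo squares \cite[Thm~5.4]{Bo2}. By Lemma~\ref{lem:lattice}, it is the same as for $r=0$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $G$ be a power series in $q$ with polynomially bounded coefficients. If the constant family $G$ is almost modular, then $G$ is a holomorphic quasimodular form of the same weight and multiplier.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma_0(n)$ with bottom row $(c_\gamma,d_\gamma)$, put $u_\gamma=c_\gamma/(c_\gamma\tau+d_\gamma)$. The transformation law of $y$ gives
\[
(G|_k\gamma)(\tau)=\sum_j\big(y^{-1}-2i\,u_\gamma\big)^jf_{j,R}(\tau)+O(e^{-cR}).
\]
Fix $\tau$ and let $R\to\infty$. As a function of $\gamma$, the left side is a pointwise limit of polynomials in $u_\gamma$ of bounded degree. It is therefore itself a polynomial $\sum_jG_j(\tau)u_\gamma^j$. Interpolation at finitely many $\gamma$ shows that the $G_j$ are holomorphic and of moderate growth. This is the definition of a quasimodular form \cite[\S5.3]{Za}.
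\end{proof}

\subsection{Proof of the main theorems}

Fix $r$ and take $N>r$.

\begin{proof}[Proof of Theorem~\ref{thm:banana}]
By \eqref{eq:summary}, the series in the theorem is congruent to
\[
\overline Y(X)\prod_{p\in\Delta}\overline Y(X_p)^{-1/12}\prod_{F_p\ \mathrm{scroll}}\overline Z_d(X_p)^{1/12},
\]
and also to the same expression with $Y_R$ in place of $Y$. Take the coefficient of $\lambda^r$, and clear its denominator by a monomial in the theta series of $X$ and the $X_p$.

The first expression shows that the result is a power series with polynomially bounded coefficients. The second shows that it is almost modular, by Proposition~\ref{prop:poisson} and Theorem~\ref{thm:OP}. Its weight exceeds that of the monomial by $2r$, and the two have the same multiplier. Lemma~\ref{lem:limit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All singular fibers are now scrolls. For every real $z$, \eqref{eq:summary} gives
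\[
Z_d(X)\prod_p\bar\eta(q^{a_p})^d\equiv\pm\,Y(X)\prod_p\left(\frac{\bar\eta(q^{a_p})^{12d}Z_d(X_p;z)}{Y(X_p;z)}\right)^{1/12}.
\]
Each bracket is $1+O(\lambda)$. Let $G$ be the coefficient of $\lambda^r$ on the left. By Theorem~\ref{thm:OP}, it is meromorphic on $\HH$, with poles only where some $\Theta_{E_8}(a_p\tau,z)$ vanishes. For any given $\tau$, a general real $z$ avoids this. So $G$ is holomorphic on $\HH$.

Now take $z=0$. As in the previous proof, $G$ times a monomial in the $E_4(a_p\tau)$ is a holomorphic quasimodular form. Since $E_4(a_p\tau)$ vanishes at no cusp, $G$ is itself a holomorphic quasimodular form. It has weight $d\mu/2+2r$ and the multiplier of $\Theta_X^d$.

The weight is additive in $(d,r)$ and the multiplier is multiplicative. Taking the logarithm of $\sum Z_dQ^d$ and setting $r=2g-2+2d$ proves the theorem.
\end{proof}

\section{Geometry of simple fibrations}\label{sec:geom}

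\subsection{Proof of Proposition~\ref{prop:local}}

Since $X$ is smooth and proper, $X^\circ$ is a weak N\'eron model of the generic fiber. Its fibers are connected, and its relative canonical bundle is generated by an invariant form. So it is the N\'eron model (cf.\ \cite[\S1]{GPa}). The monodromy is unipotent because the fibers are reduced with normal crossings. Hence $X^\circ$ is semi-Abelian and equals $\fa/\Lambda$. The torsion of $\operatorname{coker}(T-1)$ is the component group, which is trivial.

The complement of $X^\circ$ has codimension two. The invariant vector fields therefore extend to $X$ and trivialize $T^{\log}_{X/\PP^1}$. Integrating them gives the action. The triviality of $K_X$ gives $\deg\fa=-2$. Moreover $H^0(\fa)\subset H^0(T_X)=0$, so $\fa\cong\OO(-1)^2$. This proves (1).

Over $D$, the threefold $X$ is thus a smooth toroidal compactification of $X^\circ$. It is given by Mumford's construction \cite{FC} for a periodic unimodular triangulation of $\RR^k$, where $k\in\{1,2\}$ is the toric rank. Irreducibility means that there is one orbit of vertices. Up to isomorphism there is one such triangulation for each $k$. They give the scroll and the banana fiber, which proves (2).

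For a scroll, choose a basis $\delta,\alpha,\beta,\epsilon$ of the nearby lattice such that $T$ fixes $\delta,\alpha,\beta$ and $T\epsilon=\epsilon+\delta$. Up to sign, $\omega(\delta,\epsilon)=a$ and $\omega(\alpha,\beta)=b$, so $ab=n$. Changes of basis alter $\omega(\epsilon,\alpha)$ and $\omega(\epsilon,\beta)$ by arbitrary elements of $a\ZZ+b\ZZ$. By Definition~\ref{def:simple}(3), we can make both zero.

For a banana fiber, choose a basis $\delta_1,\delta_2,\epsilon_1,\epsilon_2$ with $T\delta_i=\delta_i$ and $T\epsilon_i=\epsilon_i+\delta_i$. In a basis adapted to the triangulation, the pairing between the $\delta_i$ and the $\epsilon_j$ is the quadratic form $h_1u^2+h_2v^2+h_3(u+v)^2$. Its determinant is $n$. The entry $\omega(\epsilon_1,\epsilon_2)$ can be altered by any multiple of $\gcd(h_1,h_2,h_3)=1$, so we can make it zero.

In both cases the lattice, with $\omega$ and $T$, now depends only on the type. Use $(\delta,\alpha)$, respectively $(\delta_1,\delta_2)$, as a frame of $\fa$. The remaining periods form a matrix which differs by a holomorphic function from
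\[
\operatorname{diag}\Big(\frac{\log\zeta}{2\pi i},\ i\Big),\qquad\text{respectively}\qquad\operatorname{diag}\Big(\frac{\log\zeta}{2\pi i},\ \frac{\log\zeta}{2\pi i}\Big).
\]
These two matrices define the standard models. The Riemann relations are convex, so linear interpolation gives the family $X_\sigma$. Along it, Mumford's gluing maps change only by exponentials of sections of $\fa$. Hence $[X_\sigma/\fa]$ is constant. Diagonalizing the quadratic form over $\RR$ gives the last assertion of (3). \qed

\subsection{Proof of Corollary~\ref{cor:HT}}

For general parameters, $V_8$ has Picard number two and $64$ sections, all of degree zero for the hyperplane class. It has eight singular fibers. Each is a translation scroll over an elliptic normal curve of degree $8$, with two branches crossing transversally along that curve. The group $\ZZ_8^2$ acts freely by fiberwise translation, and the quotient is the dual fibration. For these facts see \cite{GPo,GPa} and \cite[\S2]{HT}.

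On $V_8$ we use the hyperplane class. On $V_8/\ZZ_8^2$ we use the dual polarization. On $V_8/\ZZ_8$ we use the descent of the hyperplane class, which is principal. The singular fibers then have types $(1,8)$, $(8,1)$, and $(1,1)$ respectively. As the Picard number is two, $H$ is numerically symmetric and $\mu=0$. These are therefore simple fibrations of levels $8$, $8$, and $1$, and $\Theta_X$ is constant.

By Theorem~\ref{thm:main}, the numerators are quasimodular forms of weight $4(g+d-1)$ for $\Gamma_0(8)$, $\Gamma_0(8)$, and $SL_2(\ZZ)$. The curve $X_0(8)$ is rational, with four cusps and no elliptic points. So its ring of even weight forms is generated by the three-dimensional space of forms of weight two. The series $\theta(q)^4$, $\theta(q^2)^4$, and $\theta(q)^2\theta(q^2)^2$ are a basis of this space. Adjoining $E_2$ gives all quasimodular forms. (For $V_8/\ZZ_8$, our $q$ is written $q^2$ in \cite{HT}.) \qed

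\end{document}
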